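\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\cal}[1]{\mathcal{#1}}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\title{Asymptotic dimension and boundary of the free splitting graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertices of the free splitting graph of a free group of rank
$n\geq 3$ are its one-edge free splittings, two of them being adjacent
if they have a common refinement. We prove that the asymptotic dimension
of this graph is at most $72n^2$. We also identify its Gromov boundary
with a space of algebraic laminations.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of rank $n\geq 3$. A \emph{free splitting} of $F$
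is a minimal action on a simplicial tree other than a point, with trivial
edge stabilizers, considered up to equivariant homeomorphism. The
\emph{free splitting graph} ${\cal S}$ has a vertex for each free
splitting with one orbit of edges. Two vertices span an edge of length
one if some free splitting collapses onto both. Equivalently, ${\cal S}$
is the sphere graph of the connected sum of $n$ copies of
$S^1\times S^2$. It is connected and locally infinite, and it is
hyperbolic by a theorem of Handel and Mosher \cite{HM13}.

The action of ${\rm Out}(F)$ on ${\cal S}$ is an analog of the action of
a mapping class group on a curve graph. Curve graphs have finite
asymptotic dimension \cite{BeF08,BB19}, as do disk graphs of handlebodies
\cite{H19}, and the Gromov boundary of a curve graph is a space of
laminations \cite{K22}. For free groups, boundaries have been determined
for graphs obtained from ${\cal S}$ by electrification, notably the free
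factor graph \cite{BR15,H12} and the cyclic splitting graph \cite{Ho16}.
These boundaries have finite topological dimension \cite{BHW20}. For
${\cal S}$ itself the loxodromic elements are known \cite{HM19}, and a
description of the boundary by $\mathbb{R}$-trees was put forward in the
preprint \cite{H12}, of which we make no use. We know of no published
description of the boundary of ${\cal S}$, and to our knowledge it has
been open whether its asymptotic dimension is finite. Our main result is

\begin{theo}\label{dim}
The asymptotic dimension of ${\cal S}$ is at most $72n^2$.
\end{theo}

The same method determines the boundary. A \emph{line} is an unordered
pair of distinct points of $\partial F$. It is \emph{carried} by a free
factor $A$ if both points lie in $\partial A$, and it is
\emph{separable} if it is carried by a proper free factor. A line $\ell$
is \emph{recurrent} if $g_i\ell\to\ell$ for a sequence of pairwise
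distinct elements $g_i\in F$. Call a line \emph{admissible} if it is
recurrent and a limit of separable lines, but is not separable. Let
${\cal L}$ be the set of closures of $F$-orbits of admissible lines. We
give ${\cal L}$ the coarse Hausdorff topology, which is generated by the
sets $\{\Lambda\mid \Lambda\cap U\not=\emptyset\}$ for open sets of lines
$U$.

\begin{theo}\label{bdry}
There is an ${\rm Out}(F)$-equivariant homeomorphism
${\cal L}\to\partial{\cal S}$. If lines carried by vertex groups of
splittings $y_i\in{\cal S}$ converge to an admissible line $\ell$, then
the $y_i$ converge to the image of $\overline{F\ell}$.
\end{theo}

The proof has some resemblance to Hamenst\"adt's work \cite{H14} on graphs
of non-separating curves and multicurves. There the geometry of the graph
is read off from the \emph{thick} subsurfaces, those which no vertex can
avoid. One climbs a finite tower of graphs, indexed by the complexity of
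these subsurfaces, in which consecutive floors differ by coning off a
family of regions. A projection estimate, the bounded penetration
property, forces paths through the regions. The boundary turns out to
consist of the laminations which fill a thick subsurface.

We call a subgroup of $F$ thick if it has no fixed point in any free
splitting. In place of a subsurface we use the group generated by the
self-overlaps of a segment in a tree, and its complexity is the rank of
the smallest free factor containing it. Section 2 climbs the resulting
tower and shows that a sequence of folds makes only bounded progress
until one of these groups is thick. Section 3 uses thick groups to prove
the projection estimate: a suitable word forces geodesics to pass near a
given point of ${\cal S}$. Theorem \ref{dim} is proved in Section 4 by
selecting such words with bounded ambiguity, and Theorem \ref{bdry} is
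proved in Section 5. As hyperbolicity of ${\cal S}$ is known, we do not need
the combination theorem applied in \cite{H14}.

Some ideas are borrowed. Proposition \ref{tower} is a variant of
the ``two over all'' theorems of Handel and Mosher, who also follow the
free factor support of a path along a fold sequence (see the series of
papers surveyed in \cite{HM26}). We give a complete proof. Locating
points by long legal segments goes back to \cite{BF14}, and Lemma
\ref{nest} plays the role of the nesting lemma of \cite{MM99}. Covering
annuli about a base point is the method of \cite{BeF08}. Return words and
markers at local minima are familiar from symbolic dynamics and string
algorithms.

\section{Thick subgroups and folds}

All constants in this paper depend only on $n$. By an \emph{$F$-tree} we
mean a simplicial tree on which $F$ acts with trivial edge stabilizers
and without a global fixed point. It need not be minimal. Each orbit of
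edges of its minimal subtree determines a vertex of ${\cal S}$, by
collapsing all other edges. Any two of these vertices are equal or
adjacent. We choose one and use it whenever the tree appears in a
distance or a Gromov product. Thus $d(S,S')\leq1$ if the $F$-trees $S,S'$
are collapses of a common $F$-tree.

A \emph{morphism} of $F$-trees is an equivariant simplicial map which
sends edges to edges. If a morphism is not injective, then two edges
$e_1,e_2$ with a common vertex have the same image. They lie in different
orbits since edge stabilizers in the target are trivial. Identifying
$ge_1$ with $ge_2$ for all $g\in F$ is a \emph{fold}. It produces an
$F$-tree through which the morphism factors. By repetition, a surjective
morphism whose source has finitely many orbits of edges decomposes into a
\emph{fold sequence} \cite{S83}. A fold moves a tree a distance of at
most one, because folding only the first halves of $e_1,e_2$ gives a tree
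which collapses onto both the old and the new one.

\begin{definition}
A subgroup of $F$ is \emph{thick} if it is not contained in a proper free
factor. The \emph{return group} $R_S(\alpha)$ of a segment $\alpha$ in an
$F$-tree $S$ is generated by all $g\in F$ for which $\alpha\cap g\alpha$
contains an edge.
\end{definition}

Vertex stabilizers of actions with trivial edge stabilizers are free
factors. So a subgroup is thick if and only if it has no fixed point in
any $F$-tree. Since intersections of free factors are free factors, every
subgroup lies in a smallest free factor, its \emph{support}.

The first lemma says that the region belonging to a proper free factor is
coned off in ${\cal S}$.

\begin{lemma}\label{cone}
Let $P\not=F$ be a free factor and let $Y$ be a $P$-invariant subtree of
an $F$-tree $S$ which shares no edge with $gY$ for $g\notin P$. If $S'$
is obtained from $S$ by a sequence of folds, each of which identifies two
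edges of the current image of $Y$, then $d(S,S')\leq 2$.
\end{lemma}
\begin{proof}
Choose a free splitting $y$ in which $P$ fixes a vertex $p$. By the
assumption on $Y$, there is an equivariant map $e\mapsto p(e)$ from the
edges of $S$ to the vertices of $y$ with $p(e)=p$ for $e\subset Y$. Let
$\hat S\subset S\times y$ be the union of the \emph{vertical} trees
$\{v\}\times y$, for the vertices $v$ of $S$, and the \emph{horizontal}
edges $e\times\{p(e)\}$. This is an $F$-tree. Collapsing the vertical
edges gives $S$. Collapsing the horizontal edges gives a tree $Z$ which
maps equivariantly onto $y$ and hence is an $F$-tree.

The horizontal subtree $Y\times\{p\}$ projects isomorphically onto $Y$.
Therefore the first fold lifts to a fold of two of its edges. Afterwards
its image is again a horizontal subtree, and so it projects
isomorphically onto the image of $Y$. In this way all the folds lift. The
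resulting tree collapses onto $S'$. It also collapses onto $Z$, since
only horizontal edges were folded. Thus $d(S,Z)\leq1$ and
$d(Z,S')\leq 1$.
\end{proof}

\begin{proposition}\label{tower}
Let $\varphi:S_0\to S$ be a surjective morphism of $F$-trees. Suppose
that $S_0$ is covered by the translates of segments
$\alpha_1,\dots,\alpha_m$ on each of which $\varphi$ is injective. If
none of the groups $R_S(\varphi\alpha_i)$ is thick, then
$d(S_0,S)\leq(mn+1)(5m+1)$.
\end{proposition}
\begin{proof}
Decompose $\varphi$ into folds $S_0\to S_1\to\dots\to S$. We write
$\alpha_i$ for the image of $\alpha_i$ in any tree. The groups
$R_{S_t}(\alpha_i)$ increase with $t$, and so do their supports. Each
support changes at most $n$ times, since every change raises its rank.
Hence the set of indices splits into at most $mn+1$ intervals on which
all supports are constant. It suffices to show that $d(S_s,S_t)\leq 5m$
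for such an interval $[s,t]$. Let $P_i\not=F$ be the support of the
return group of $\alpha_i$ on this interval.

Consider any factorization $S_s\to S'\to S_t$ into surjective morphisms.
The group $R_i=R_{S'}(\alpha_i)$ lies between the return groups in $S_s$
and in $S_t$, so its support is $P_i$ as well. Put
$Y_i=P_i\alpha_i\subset S'$. If $Y_i$ shares an edge with $gY_i$, then
$g\in P_iR_iP_i=P_i$.

We claim that $Y_i$ is connected. The set $R_i\alpha_i$ is connected by
the definition of $R_i$. Collapse each component of $Y_i$ to a point.
This gives an action of $P_i$ on a tree with trivial edge stabilizers.
The stabilizer of the component containing $R_i\alpha_i$ is therefore a
free factor of $P_i$, and it contains $R_i$. So it equals $P_i$, and the
claim follows.

Now start with $S_s$. Fold adjacent edges of $Y_1$ with the same image in
$S_t$ until $Y_1$ maps injectively to $S_t$. Then do the same for
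$Y_2,\dots,Y_m$ in turn. By the previous two paragraphs, Lemma
\ref{cone} applies to each of these $m$ steps. We arrive at a tree $S'$
with $d(S_s,S')\leq 2m$ in which every $Y_i$ maps injectively to $S_t$.

Let $e$ be an edge of the minimal subtree of $S_t$. For each $i$ there is
at most one coset $gP_i$ with $e\subset gP_i\alpha_i$. Thus $e$ has at
most $m$ preimages in $S'$. In a fold sequence from $S'$ to $S_t$, at
most $m-1$ folds involve edges lying over $Fe$. The other folds do not
change the $F$-tree obtained by collapsing all edges not lying over $Fe$.
Consequently $d(S',S_t)\leq 3m$.
\end{proof}

\section{Heights on the free splitting graph}

In this section we use words to locate points of ${\cal S}$. The outcome
is Proposition \ref{locate}.

A \emph{base tree} is a minimal $F$-tree $T$ on which $F$ acts freely.
Its edges have length one, and segments have vertices as endpoints. A
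\emph{natural edge} is a maximal segment with no branch point in its
interior. There are between $n$ and $3n-3$ orbits of natural edges. A
segment is \emph{full} if it contains a translate of every natural edge.
For an invariant subgraph $B$ let ${\rm vol}(B)$ be its number of orbits
of edges.

A \emph{word} over $T$ is an $F$-orbit of non-degenerate unoriented
segments of $T$. These segments are its \emph{copies}. Subwords and
concatenations have the evident meaning. Segments are called
\emph{disjoint} if they share no edge.

A \emph{labelled tree} over $T$ is an $F$-tree $G$ with finitely many
orbits of edges, together with a morphism $f:G\to T$ such that at every
vertex of $G$ there are two edges with different images. Then $G$ is
itself a base tree. A segment $\gamma\subset G$ is \emph{legal} if $f$ is
injective on it, and in this case the word of $f(\gamma)$ is \emph{read
along} $\gamma$. Natural edges are legal, and legal segments extend to
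legal lines. Let $E(G)$ be the finite set of words read along subsegments
of natural edges of $G$.

For labelled trees $G,H$ over $T$ we write $G\to H$ if the labelling of
$G$ factors through that of $H$. Then $G$ is also labelled over $H$, and
all trees in a fold sequence from $G$ to $H$ are labelled over $T$.

\begin{definition}
For a word $u$ and a segment or line $\sigma\subset T$, let $R(u,\sigma)$
be the group generated by all $g$ such that $\sigma\cap g\sigma$ contains
a copy of $u$. Write $u\prec w$ if a copy $\sigma$ of the word $w$
contains two disjoint copies of $u$ and $R(u,\sigma)$ is thick. A
\emph{chain} is a finite or infinite sequence $w_0\prec w_1\prec\cdots$.
\end{definition}

The relation $u\prec w$ persists if $u$ is shortened or $w$ is extended.
In a chain, $w_k$ contains $2^j$ disjoint copies of $w_{k-j}$. Therefore
\begin{equation}\label{cut}
\text{if $w_k$ is cut into at most $2^j$ pieces, then some piece
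contains $w_{k-j}$.}
\end{equation}

\begin{lemma}\label{chains}
There is an integer $\Theta>0$ with the following property. Let $G\to H$
be labelled trees with $d(G,H)\geq m\Theta$ for some $m\geq1$, and let
$w_0\in E(H)$. Then there is a chain $w_0\prec\dots\prec w_m$ such that
$w_m\in E(G)$ and every word of $E(H)$ is a proper subword of $w_1$. In
particular, $E(H)\subset E(G)$.
\end{lemma}
\begin{proof}
By subdividing a fold sequence from $G$ to $H$ we reduce to $m=1$. Let
$\beta$ be a natural edge of $H$ in which $w_0$ is read, and let
$\epsilon$ be an edge of $\beta$. Collapse all edges of $H$ outside
$F\epsilon$, and their preimages in $G$. This gives a surjective morphism
$S_0\to S$ with $d(G,S_0)\leq1$ and $d(H,S)\leq 1$.

View a natural edge of $G$ as a segment in $H$. It can be cut into at
most three pieces, each of which either contains at most one translate of
$\epsilon$, or begins and ends with a translate of $\beta$. Altogether we
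get at most $9n$ orbits of pieces. If $\Theta$ is large, then by
Proposition \ref{tower} the image in $S$ of some piece $\alpha$ has a
thick return group $R$. This piece is of the second kind. So $R$ is
generated by the elements $g$ for which $\alpha\cap g\alpha\subset H$
contains a translate of $\beta$.

As $R$ is non-trivial, $\alpha$ contains two translates of $\beta$. Hence
$w_0\prec w_1$ for the word $w_1$ read along $\alpha$. Moreover $\alpha$
is a union of natural edges of $H$. If it missed an orbit of natural
edges, then $R$ would fix a vertex of the corresponding one-edge
splitting. Thus $\alpha$ is full.
\end{proof}

The next lemma is a form of bounded cancellation in which length is
replaced by the number of pieces.

\begin{lemma}\label{cancel}
There is a number $b>0$ with the following property. Let $B$ be an
invariant union of natural edges of a labelled tree $G$. Let
$\gamma,\gamma'\subset B$ be disjoint legal segments with the same image
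$\sigma\subset T$. Then $\sigma$ is a concatenation of at most $b$ words,
each of which is read inside a natural edge of $B$.
\end{lemma}
\begin{proof}
We first show that $\sigma$ has length at most $2{\rm vol}(B)$. Follow
the images of $\gamma,\gamma'$ and $B$ along a fold sequence from $G$ to
$T$. The number of common edges of $\gamma$ and $\gamma'$ grows from zero
to the length of $\sigma$. A fold identifies edges only in pairs
$\{ge_1,ge_2\}$ with a common vertex. So a new common edge comes from an
edge of $\gamma$ which is not contained in $\gamma'$ but has an endpoint
on $\gamma'$. Since $\gamma\cap\gamma'$ is connected, there are at most
two such edges. If a fold creates a common edge, then both $e_1$ and
$e_2$ lie in the image of $B$, and the volume of this image drops by one.
This gives the bound.

Now induct on the number $m\leq 3n-3$ of orbits of natural edges in $B$.
Let $e$ be a longest natural edge of $B$. The segment $\sigma$ is at most
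$2m$ times as long as $e$. Hence each of $\gamma,\gamma'$ shares an edge
with at most $2m+2$ translates of $e$. The parts of $\sigma$ lying under
these translates are covered by at most $4m+4$ words read in $e$. The
rest of $\sigma$ consists of at most $4m+5$ segments. Over each of them
both $\gamma$ and $\gamma'$ avoid the interiors of the translates of $e$,
so the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{nest}
There is an integer $c_0>0$ such that the following holds for every chain
$(w_k)$, every $k\geq c_0$ and every labelled tree $G$.
\begin{enumerate}
\item Let $Y\subset G$ be a subtree which is a union of natural edges,
shares no edge with its other translates, and whose stabilizer is not
thick. If $w_k$ is read in $Y$, then $w_{k-c_0}$ is read inside a natural
edge of $Y$.
\item If $w_k$ is read in $G$ along a segment which is not full, then
$w_{k-c_0}\in E(G)$.
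\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $w_k$ be read along $\gamma\subset Y$. The thick group
$R(w_{k-1},f(\gamma))$ does not stabilize $Y$. So there is some $g$ with
$gY\not=Y$ for which $f(\gamma)\cap gf(\gamma)$ contains a copy of
$w_{k-1}$. The subsegments of $\gamma$ and $g\gamma$ over this copy are
disjoint. Apply Lemma \ref{cancel} to $B=FY$, and then (\ref{cut}).

(2) Let $e$ be a natural edge with no translate in the segment. The
segment has at most three pieces, each lying in a translate of $e$ or in
a component of the complement of the interiors of these translates. Such
a component satisfies the hypotheses of (1). Use (\ref{cut}) and (1), and
increase $c_0$ by two.
\end{proof}

Next we attach words to a vertex $y$ of ${\cal S}$. The stabilizer $A_v$
of a vertex $v$ of the tree $y$ is a non-trivial proper free factor. Let
$Y_v\subset T$ be its minimal subtree, and let $L(y)$ be the set of words
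which have a copy in some $Y_v$.

\begin{lemma}\label{cores}
Let $y$ be a vertex of ${\cal S}$.
\begin{enumerate}
\item There is a labelled tree $G_y$ with $d(G_y,y)\leq1$ which contains
a copy of each $Y_v$, and these copies satisfy the hypotheses of Lemma
\ref{nest}(1).
\item If $v,v'$ are adjacent in $y$, then every segment from $Y_v$ to
$Y_{v'}$ is a concatenation of at most five words of $L(y)\cup E(T)$.
\item If $G$ is a labelled tree and $w\in E(G)$, then $w\in L(y')$ for
some one-edge collapse $y'$ of $G$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For each edge $vv'$ of $y$ choose equivariantly a shortest segment
from $Y_v$ to $Y_{v'}$, with vertices as endpoints, and call it the
\emph{bridge}. Replace each vertex $v$ of $y$ by a copy of $Y_v$, and
each edge by a copy of its bridge, collapsing it if the bridge is a
point. The result is $G_y$. It has the stated properties because the
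$Y_v$ have no leaves and the bridges are segments.

(2) It suffices to show that a non-degenerate bridge consists of at most
three natural edges of $T$. In this situation $G_y\to T$ is locally
injective, except that two bridges may leave the same point of some $Y_v$
in the same direction. If this does not happen, then $G_y=T$ and the
bridge is a natural edge. Otherwise the bridge has the form $[p,gp]$ for
some $g\in F$. It runs from $p$ to the axis of $g$, along a fundamental
domain of the axis, and on to $gp$. Fold the last of these three parts
equivariantly onto the translate of the first. The resulting map to $T$
is locally injective and so is an isomorphism. The three parts are then
natural edges of $T$.

(3) Work in the finite graph $G/F$, starting with the natural edge in
which $w$ is read. Prolong it legally forward until its endpoint is a
vertex visited before. Then prolong it legally backward, by at least one
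edge, until again a vertex is repeated. The image is a connected subgraph
of rank at most two. Every vertex of it is the image of an interior
vertex of the legal path. Hence our natural edge extends to a legal line
in a lift of this subgraph. As $n\geq3$, the subgraph misses a natural
edge. Let $y'$ be the corresponding one-edge collapse. The line is
carried by a vertex group $A_v$ of $y'$, so its image lies in $Y_v$.
\end{proof}

Fix a chain $(w_k)$ over $T$. The \emph{height} $h(G)$ of a labelled tree
is the largest $k$ with $w_k\in E(G)$, and it is $0$ if there is none.
Define $h(y)$ for a vertex $y$ of ${\cal S}$ in the same way, using
$L(y)$. By Lemmas \ref{nest}(1) and \ref{cores}(1) we have
$h(y)\leq h(G_y)+c_0<\infty$. A natural edge of $T$ does not contain two
copies of one word, so $h(T)=0$.

\begin{proposition}\label{lip}
There is a number $c>0$, independent of $T$ and of the chain, such that
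\[|h(X)-h(X')|\leq c\,(d(X,X')+1)\]
whenever each of $X,X'$ is a labelled tree or a vertex of ${\cal S}$.
\end{proposition}
\begin{proof}
Let $U$ be a base tree from which $y$ is obtained by collapsing natural
edges. Let $f:U\to T$ be any equivariant map which sends branch points to
vertices and natural edges onto possibly degenerate segments. We claim
that for a constant $c_1$, if $w_k\in L(y)$ and $k\geq c_1$, then
$w_{k-c_1}$ has a copy in the image of a natural edge of $U$.

By Lemmas \ref{nest}(1) and \ref{cores}(1), $w_{k-c_0}$ has a copy in a
segment $\sigma\subset Y_v$ which comes from a natural edge of $G_y$. The
interior of $\sigma$ contains no branch point of $Y_v$ and meets each
$A_v$-orbit at most once. Let $U_v\subset U$ be the preimage of $v$. Then
$f(U_v)$ is an $A_v$-invariant subtree and so contains $Y_v$. Thus $Y_v$
is covered by the segments $f(\alpha)\cap Y_v$, where $\alpha$ is a
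natural edge in $U_v$. Their endpoints form at most $6n-6$ orbits under
$A_v$. These points cut $\sigma$ into fewer than $6n$ pieces, and each
piece lies in some $f(\alpha)$. The claim follows from (\ref{cut}).

Applying the claim to a labelled tree $G$ gives $h(G)\geq h(y)-c_1$ for
every one-edge collapse $y$ of $G$. By Lemma \ref{cores}(3), we also have
$h(y)\geq h(G)$ for one such $y$. So it remains to compare adjacent
vertices $y,y'$ of ${\cal S}$.

Choose a base tree $U$ which collapses onto both. Define $f$ so that each
branch point lying over a vertex $v'$ of $y'$ is sent to a vertex of the
corresponding subtree $Y_{v'}$. By Lemma \ref{cores}(2), the image of
each natural edge is a concatenation of at most five words of
$L(y')\cup E(T)$. Since $w_j\notin E(T)$ for $j\geq1$, the claim and
(\ref{cut}) give $h(y')\geq h(y)-c_1-3$.
\end{proof}

We write $(X|X')_Z=\frac12(d(X,Z)+d(X',Z)-d(X,X'))$ and choose $\delta$
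so that $(X|X'')_Z\geq\min\{(X|X')_Z,(X'|X'')_Z\}-\delta$ for all
$X,X',X'',Z$. The next statement is in essence due to \cite{HM13}. We
derive it here because our conventions on folds are different.

\begin{corollary}\label{straight}
There is a number $\kappa>0$ such that $(G|T)_H\leq\kappa$ for every base
tree $T$ and all labelled trees $G\to H$ over $T$.
\end{corollary}
\begin{proof}
Take a fold sequence from $G$ through $H$ to $T$ and run it backward. Put
$H_0=T$, and let $H_{k+1}$ be the first tree after $H_k$ at distance
$\Theta$ from $H_k$, as long as there is one. Every tree of the sequence
is within $\Theta$ of some $H_k$, and $G$ is within $\Theta$ of the last
one. Lemma \ref{chains} yields a chain with $w_k\in E(H_k)$ such that
$w_{k+1}$ is longer than all words of $E(H_k)$. Thus $h(H_k)=k$. By
Proposition \ref{lip}, the $H_k$ form a uniform quasi-geodesic, and the
corollary follows from hyperbolicity.
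\end{proof}

From now on, unless stated otherwise, the base tree is the Cayley tree
$o$ of a fixed basis of $F$. Put $|X|=d(o,X)$ and $(X|X')=(X|X')_o$. For
each labelled tree $G$ fix a fold sequence to $o$. For an integer
$0\leq s\leq|G|$, let $G_s$ be the tree with $|G_s|=s$ which comes last
in this sequence. Then $G\to G_t\to G_s$ for $t\geq s$, and Corollary
\ref{straight} gives
\begin{equation}\label{prod}
(G|G_s)\geq s-\kappa.
\end{equation}

\begin{proposition}\label{locate}
There is an integer $C>0$ such that for all labelled trees $G,G'$ the
following holds.
\begin{enumerate}
\item If $(G|G')\geq s+C$ then $E(G_s)\subset E(G')$.
\item There is a word $w\in E(G)$ such that $(G|y)\geq|G|-C$ whenever
$w\in L(y)$, and $(G|G'')\geq |G|-C$ whenever $w\in E(G'')$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Put $t=s+C-\Theta$. By (\ref{prod}) and hyperbolicity,
$d(G_t,G'_t)\leq 2\kappa+4\delta$. Given $w_0\in E(G_s)$, Lemma
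\ref{chains} provides a chain starting at $w_0$ for which
$h(G_t)\geq\lfloor C/\Theta\rfloor-1$. For large $C$, Proposition
\ref{lip} shows that $h(G'_t)\geq1$, so $w_0\in E(G'_t)$. Finally,
$E(G'_t)\subset E(G')$ by Lemma \ref{chains}.

(2) By Lemma \ref{cores}(3) it is enough to treat vertices $y$. Fix an
integer $D>2\kappa+\delta$, and then an integer $m$ which is large
compared with $cD$ and $c_0$. We may assume that $|G|\geq m\Theta$. Put
$H=G_{|G|-m\Theta}$. Apply Lemma \ref{chains} with $H$ as the base tree.
It gives a chain $w_0\prec\dots\prec w_m$ of words \emph{over $H$} such
that $w_1$ is full and $w_m$ is read in a natural edge of $G$. In
particular, the copies of $w_m$ in $H$ are legal over $o$. Let
$w\in E(G)$ be the word over $o$ read along them.

Suppose that $w\in L(y)$. Then there are a copy $\gamma\subset H$ of
$w_m$ and a line $\ell\subset H$, carried by a vertex group of $y$, such
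that the line in $o$ with the same endpoints as $\ell$ contains
$f(\gamma)$. We use the bounded backtracking lemma
\cite[Lemma 3.1]{GJLL98}: the image of any segment $[p,q]\subset H$ lies
within distance ${\rm vol}(H)$ of $[f(p),f(q)]$. A point
$z\in\gamma-\ell$ separates $\ell$ from an endpoint $q$ of $\gamma$, or
equals such an endpoint. There is a point $q'\in\ell$ with $f(q')=f(q)$.
As $z\in[q,q']$ and $\gamma$ is legal, $z$ is within ${\rm vol}(H)$ of
$q$. But $\gamma$ contains four disjoint copies of $w_{m-2}$, each of
length at least ${\rm vol}(H)$. Hence one of them lies in $\ell$.

Now form $L(y)$, $G_y$ and heights over the base tree $H$. We have just
seen that $h(y)\geq m-2$. By Proposition \ref{lip}, $d(G_y,H)\geq D$. So
a fold sequence from $G_y$ to $H$ contains a tree $K$ with $d(K,H)=D$,
and $h(K)\leq c(D+1)$. The word $w_{m-2}$ is read in $G_y$, hence along a
segment $\gamma'\subset K$. The word $w_{m-4}$ is read in the interior of
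$\gamma'$, and by Lemma \ref{nest}(2) it is read along a full segment.
Thus every vertex of $K$ is an interior point of a translate of
$\gamma'$. Since $\gamma'$ maps injectively to $o$, the composition
$K\to H\to o$ makes $K$ a labelled tree over $o$.

We can therefore apply Corollary \ref{straight} twice, with base trees
$o$ and $H$. This gives $(K|o)_H\leq\kappa$ and
$(K|G_y)_H=D-(G_y|H)_K\geq D-\kappa$. By the choice of $D$ it follows
that $(G_y|o)_H\leq\kappa+\delta$. Hence
$(y|H)\geq|H|-\kappa-\delta-1$. Together with (\ref{prod}) this proves
(2).
\end{proof}

\section{Proof of Theorem \ref{dim}}

By Proposition \ref{locate}, nearby trees share words which determine
where they are. We have to select such words so that only boundedly many
selections occur near a given tree.

An \emph{edge word} is a word which belongs to $E(G)$ for some labelled
tree $G$. The \emph{depth} of a word is the smallest value of $|K|$ among
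the labelled trees $K$ in which it is read along a segment that is not
full (and $\infty$ if there is none). Passing to a subword does not
increase depth, and the words of $E(G)$ have depth at most $|G|$.

\begin{lemma}\label{depth}
There is an integer $g\geq3\Theta$ with the following properties. If
$(G|G')\geq s+g$ then $E(G_s)\subset E(G'_{s+g})$. If $a\geq1$ and
$|G|\geq a+g$, then $E(G)$ contains a word of depth at least $a$.
Moreover, let $w$ be an edge word of depth at least $a+g$. Then:
\begin{enumerate}
\item $w$ contains three disjoint copies of a word which has five
disjoint subwords of depth at least $a$.
\item If $w\in E(G)\cap E(G')$ then $(G|G')\geq a$.
\item If $w$ is read in a proper invariant union $B$ of natural edges of
a labelled tree, then some natural edge of $B$ has depth at least $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $(G|G')\geq s+g$ then $(G|G'_{s+g})\geq s+g-\kappa-\delta$ by
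(\ref{prod}). So the first assertion follows from Proposition
\ref{locate}(1).

Put $g_0=C+c_0\Theta$ and suppose that $|G|\geq a+g_0$. Let $v_0$ be the
word given by Proposition \ref{locate}(2) for $G_{a+C}$. Every $K$ with
$v_0\in E(K)$ satisfies $|K|\geq(G_{a+C}|K)\geq a$. Extend $v_0$ to a
chain with $v_{c_0}\in E(G)$. By Lemma \ref{nest}(2), $v_{c_0}$ has depth
at least $a$. This proves the second assertion for every $g\geq g_0$.

Now let $w\in E(G)$ have depth at least $a+g$. Then $|G|\geq a+g$, and
$w$ is read in $H=G_{a+g-1}$ along a full segment. So $w$ contains every
word of $E(H)$. One of these is the word given by Proposition
\ref{locate}(2) for $H$, and (2) follows from (\ref{prod}) for large $g$.
Next choose $z_0\in E(G_{a+g_0})$ of depth at least $a$. For large $g$ it
starts a chain which ends in a word $z_m\in E(H)$ with
$m=\max\{5,c_0\}$. As $w$ contains $z_m$, this gives (1), and Lemma
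\ref{nest}(1), applied to a component of $B$, gives (3).
\end{proof}

Fix a total order on the set of words, and for the moment fix $a\geq1$. A
\emph{window} is a word of depth at least $a$ all of whose proper
subwords have smaller depth. The windows of an oriented segment $u$ are
its subsegments which are copies of such words. None of them contains
another, so they are linearly ordered along $u$. Two windows of $u$ are
\emph{neighbors} if no window lies between them and is disjoint from
both.

A window $\omega$ is a \emph{marker} of $u$ if it is preceded by two
disjoint windows, is followed by two disjoint windows, and its word is
least among the words of $\omega$ and its neighbors. Here ``preceded''
and ``followed'' include disjointness from $\omega$. Let
$\lambda_u(\omega)$ be the largest number of disjoint windows of $u$
which precede $\omega$. Define $\mu(u)$ to be the word of the first
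marker $\omega$ of $u$ with $\lambda_u(\omega)\geq4$, if there is one.

\begin{lemma}\label{marker}
\begin{enumerate}
\item If $u$ is an initial segment of $u'$ and $\mu(u)$ is defined, then
$\mu(u')=\mu(u)$.
\item If $u$ is an oriented edge word of depth at least $a+g$, then
$\mu(u)$ is defined.
\item Suppose that $\mu(e)$ is defined. Consider all segments $pe$ ending
in $e$ such that $p$ does not contain two disjoint windows. Then
$\mu(pe)$ is defined and takes at most two values.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $\omega$ is preceded and followed by two disjoint windows in
$u$. Since windows are not nested, every neighbor of $\omega$ in an
extension of $u$ already lies in $u$. So whether $\omega$ is a marker
does not change when $u$ is extended at either end. This implies (1).

For (2), take three copies of a word as in Lemma \ref{depth}(1), and let
$\sigma\subset u$ be the segment they span. The least word of a window of
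$\sigma$ occurs as a window $\omega$ of $\sigma$ which is contained in
neither the first nor the last copy. Indeed, an occurrence in one of
these copies yields one in the middle copy. Then $\omega$ is preceded and
followed by four disjoint windows of $\sigma$. It is a marker of
$\sigma$, and hence of $u$.

For (3), the marker $\omega_e$ defining $\mu(e)$ is also a marker of
$pe$. So $\mu(pe)$ is defined by a marker $\omega$ which comes no later
than $\omega_e$. Among four disjoint windows preceding $\omega$, at most
one lies in $p$ and at most one straddles the junction of $p$ and $e$.
Thus $\omega$ is a marker of $e$. Either $\omega=\omega_e$ or
$\lambda_e(\omega)\in\{2,3\}$. Markers with different words are not
neighbors, so their values of $\lambda_e$ differ by at least two. Hence
the second case contributes at most one word.
\end{proof}

\begin{proposition}\label{select}
Let $r\geq1$ be an integer and let $t=r+30ng$. To each labelled tree $G$
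with $|G|\geq t$ one can assign one of at most $36n^2$ colors, and a
non-empty set $W(G)\subset E(G_t)$ of words of depth at least $r+g$, so
that the following holds. If $G,G'$ have the same color and
$(G|G')\geq t$, then $W(G)=W(G')$.
\end{proposition}
\begin{proof}
Put $N=12n$ and $E_k(G)=E(G_{r+(6n+N+k)g})$ for $-N\leq k\leq N$. These
sets increase with $k$. Call $G,G'$ \emph{close} if $(G|G')\geq t$. For
close trees, Lemma \ref{depth} gives
\begin{equation}\label{inter}
E_k(G)\subset E_{k+1}(G')\quad(-N\leq k<N).
\end{equation}

Let $K=G_{r+6ng}$, so that $E(K)=E_{-N}(G)$. This tree has at most $3n-3$
orbits of natural edges. We can therefore choose one of the $3n-2$
numbers
\[a\in\{r+g,\,r+3g,\,\dots,\,r+(6n-5)g\}\]
so that no natural edge of $K$ has depth in $[a-g,a+g)$. Windows and
$\mu$ refer to this $a$. Call a natural edge of $K$ \emph{deep} if its
depth is at least $a+g$, and \emph{shallow} otherwise. There is a deep
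edge because $|K|\geq a+2g$. By Lemma \ref{depth}(3), applied with $a-g$
in place of $a$, an edge word read in the union of the shallow edges
contains no window.

For $2\leq i\leq N$ let $M_i(G)$ be the set of all words $\mu(u)$, where
$u$ is an oriented word of $E_i(G)$ such that $\mu(u)$ is defined and $u$
begins with a window not belonging to $E_{-i}(G)$. These sets increase
with $i$.

We claim that $M_i(G)$ has at most $12n-12$ elements. Let $u$ be as in
the definition, and read it along a segment of $K$. Its initial window
does not belong to $E(K)$, so it has a branch point $z$ of $K$ in its
interior. The part of $u$ before $z$ contains no window. After $z$, the
segment runs through shallow edges, possibly none, and this part contains
no window either. It cannot end there, since $\mu(u)$ is defined. So it
enters a deep oriented natural edge $e$ at its initial vertex. The part
$p$ of $u$ before $e$ does not contain two disjoint windows, and one of
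$u$ and $pe$ is an initial segment of the other. By Lemma \ref{marker},
$\mu(u)=\mu(pe)$ is one of two words determined by $e$. There are at most
$6n-6$ orbits of oriented natural edges, and the claim follows.

Consequently $M_i(G)=M_{i+1}(G)$ for some $i$ with $2\leq i<N$. Choose
such an $i$ and give $G$ the color $(a,i)$. There are at most $36n^2$
colors. If $M_i(G)\not=\emptyset$, put $W(G)=M_i(G)$. Otherwise let
$W(G)$ be the set of all windows in $E_0(G)$, which is non-empty by Lemma
\ref{depth}.

Let $G,G'$ be close and of the same color. By (\ref{inter}),
\[M_i(G')\subset M_{i+1}(G)=M_i(G),\]
and by symmetry $M_i(G)=M_i(G')$. If this set is non-empty we are done.

Suppose that it is empty, so that $M_2(G)=\emptyset$. Let $w_0\in E_1(G)$
be a window. Since $g\geq 3\Theta$, Lemma \ref{chains} gives a chain
$w_0\prec\dots\prec w_3$ with $w_3\in E_2(G)$ in which $w_1$ contains all
words of $E_1(G)$. One of these words has depth at least $a+g$. As $w_3$
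contains two disjoint copies of $w_1$, it has an oriented subword $u$
which begins with $w_0$ and contains $w_1$. By Lemma \ref{marker}(2),
$\mu(u)$ is defined. Since $M_2(G)$ is empty, we must have
$w_0\in E_{-2}(G)$.

Thus $E_{-1}(G)$, $E_0(G)$ and $E_1(G)$ contain the same windows. By
(\ref{inter}) we have $E_{-1}(G)\subset E_0(G')\subset E_1(G)$, and
therefore $W(G)=W(G')$.
\end{proof}

\textit{Proof of Theorem \ref{dim}:}
By Lemma \ref{cores}(1), every vertex of ${\cal S}$ is within distance
one of a labelled tree. So it suffices to do the following for every
integer $R\geq1$: color the labelled trees with $72n^2$ colors so that
any two trees joined by a monochromatic sequence with steps of length at
most $R$ are a uniformly bounded distance apart.

Consider the annuli $A_l=\{G\mid lR\leq|G|<(l+1)R\}$. Use one palette of
$36n^2$ colors for even $l$ and another for odd $l$. A monochromatic
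sequence then stays in a single annulus $A_l$. Put $t=(l-1)R$ and
$r=t-30ng$. If $r<1$, then the diameter of $A_l$ is bounded in terms of
$R$ and $n$, and we use one color. Otherwise color $A_l$ by Proposition
\ref{select}.

Trees in $A_l$ at distance at most $R$ have Gromov product at least $t$.
Hence $W$ is constant along a monochromatic sequence. If $G,G'$ are its
ends, then $E(G_t)$ and $E(G'_t)$ share a word of depth at least $r+g$.
Lemma \ref{depth}(2) gives $(G_t|G'_t)\geq r$, that is,
$d(G_t,G'_t)\leq 60ng$. By (\ref{prod}), the distances $d(G,G_t)$ and
$d(G',G'_t)$ are at most $2R+2\kappa$. Thus
$d(G,G')\leq 60ng+4R+4\kappa$. \qed

\section{The Gromov boundary}

We view lines as bi-infinite geodesics in $o$. A closed invariant set of
lines is determined by the set of words which have a copy in one of its
lines, and we identify the two. With this convention the topology of
${\cal L}$ is generated by the sets $\{\Lambda\mid w\in\Lambda\}$, where
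$w$ is a word. A line is recurrent if and only if each of its words has
infinitely many copies in it. It is a limit of separable lines if and
only if each of its words belongs to some $L(y)$.

\begin{lemma}\label{lam}
A set of words belongs to ${\cal L}$ if and only if it consists of the
subwords of the terms of an infinite chain $(w_k)$ such that each $w_k$
belongs to some $L(y)$.
\end{lemma}
\begin{proof}
Given such a chain, choose copies of $w_0,w_2,w_4,\dots$, each in the
interior of the next. Their union is a recurrent line which is a limit of
separable lines. If it were separable, then all $w_k$ would belong to a
single $L(y)$. This is impossible since $h(y)<\infty$.

Conversely, let $\ell$ be admissible and let $u$ be one of its words. We
claim that $R(u,\ell)$ is thick. Otherwise it lies in a proper free
factor $A$, with minimal subtree $Y\subset o$. Let $\sigma\subset\ell$ be
any segment containing a copy of $u$. Infinitely many translates of
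$\sigma$ lie in $\ell$, and all of them are translates by elements of
$A$. They accumulate at an end of $\ell$ and stay a bounded distance from
$Y$. So a ray of $\ell$ toward this end lies in $Y$. This ray contains an
$A$-translate of $\sigma$, and hence $\sigma\subset Y$. Thus
$\ell\subset Y$, which contradicts the fact that $\ell$ is not separable.

The group $R(u,\ell)$ is the increasing union of the groups
$R(u,\sigma)$, and their supports stabilize. So $u\prec\sigma$ for all
sufficiently large segments $\sigma\subset\ell$. Repeating this gives a
chain which exhausts $\ell$.
\end{proof}

\textit{Proof of Theorem \ref{bdry}:}
For $\xi\in\partial{\cal S}$ let $\Lambda(\xi)$ be the set of words which
belong to $E(G)$ for all labelled trees $G$ in some neighborhood of
$\xi$. Let $G^i$ be any labelled trees converging to $\xi$. Proposition
\ref{locate}(1) and (\ref{prod}) give, respectively, the following two
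facts.
\begin{enumerate}
\item[a)] For fixed $s$ and large $i$ we have
$E(G^i_s)\subset\Lambda(\xi)$.
\item[b)] A given finite subset of $\Lambda(\xi)$ lies in $E(G^i_s)$ if
$s$ is large and then $i$ is large.
\end{enumerate}

Let $u,u'\in\Lambda(\xi)$. By b), both belong to some $E(G^i_s)$, and by
a) we may assume that $E(G^i_{s+\Theta})\subset\Lambda(\xi)$. Lemma
\ref{chains} gives a word $w\in\Lambda(\xi)$ which contains $u'$ and
satisfies $u\prec w$. So $\Lambda(\xi)$ is exhausted by a chain. By
Lemmas \ref{cores}(3) and \ref{lam}, we have $\Lambda(\xi)\in{\cal L}$.

By its definition, $\Lambda(\xi')$ contains a given word of
$\Lambda(\xi)$ for all $\xi'$ near $\xi$. Conversely, apply Proposition
\ref{locate}(2) to $G^i_s$ and use a). This shows that
\begin{enumerate}
\item[c)] for every neighborhood of $\xi$ in
${\cal S}\cup\partial{\cal S}$ there is a word $w\in\Lambda(\xi)$ such
that the neighborhood contains every $y$ with $w\in L(y)$ and every
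$\xi'$ with $w\in\Lambda(\xi')$.
\end{enumerate}
Thus $\xi\mapsto\Lambda(\xi)$ is injective and is a homeomorphism onto
its image.

To see that it is onto, let $\Lambda\in{\cal L}$ be exhausted by a chain
$(w_k)$ with $w_k\in L(y_k)$. Put $G^k=G_{y_k}$. Then
$w_{k-c_0}\in E(G^k)$, so $|G^k|\to\infty$ by Proposition \ref{lip}.
Suppose that $h(G^k_s)\leq j$ and $k\geq j+2c_0+1$. The word
$w_{j+c_0+1}$ is read in $G^k_s$, and by Lemma \ref{nest}(2) it is read
along a full segment. Hence
\begin{equation}\label{inside}
\text{every word of $E(G^k_s)$ is a subword of $w_{j+c_0+1}$.}
\end{equation}

This has two consequences. First, $h(G^k_s)\leq c(s+1)$, so
$E(G^k_s)\subset\Lambda$ for fixed $s$ and large $k$. Second, by Lemma
\ref{chains} the set $E(G^k_s)$ contains a word of length at least
$2^{\lfloor s/\Theta\rfloor}$. For fixed $j$, this contradicts
(\ref{inside}) when $s$ is large. So $w_j\in E(G^k_s)$ for large $s$ and
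$k$.

By the first consequence, the word given by Proposition \ref{locate}(2)
for $G^k_s$ lies in $\Lambda$. It therefore lies in $L(y_l)$ for all
large $l$. This gives $(y_l|y_{l'})\geq s-C-\delta$ for all large $l,l'$.
As $s$ is arbitrary, the $y_l$ and the $G^l$ converge to a point
$\xi\in\partial{\cal S}$. The first consequence and b) show that
$\Lambda(\xi)\subset\Lambda$. The second and a) show that
$\Lambda\subset\Lambda(\xi)$.

Finally, suppose that lines carried by vertex groups of $y_i$ converge to
an admissible line $\ell$ with $\overline{F\ell}=\Lambda(\xi)$. Every
word of $\Lambda(\xi)$ then lies in $L(y_i)$ for large $i$, so
$y_i\to\xi$ by c). This describes the inverse of
$\xi\mapsto\Lambda(\xi)$ without reference to a basis of $F$, and
equivariance follows. \qed

\bigskip

\noindent
{\bf Example:} Let $\phi\in{\rm Out}(F)$ be fully irreducible. The leaves
of its attracting lamination are recurrent, are limits of axes of
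iterates of a primitive element, and are not separable \cite{BFH97}. So
this lamination belongs to ${\cal L}$. By Theorem \ref{bdry} it is the
attracting fixed point of $\phi$ in $\partial{\cal S}$.

\bigskip

\noindent
{\bf Remark:} Theorem \ref{dim} gives an upper bound only. We do not know
whether the asymptotic dimension of ${\cal S}$ is bounded by a linear
function of $n$.

\end{document}
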